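\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem*{claim}{Claim}

\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Hardness of strong irreducibility]{Strong irreducibility of Heegaard splittings and finiteness of Goeritz groups are PSPACE-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that it is $\PSPACE$-hard to decide from a Heegaard diagram whether the splitting is strongly irreducible, and whether its Goeritz group is finite.
Both results hold for closed hyperbolic $3$-manifolds, and the second holds for splittings of Hempel distance exactly two.
Hence no efficient diagrammatic criterion characterizes either property, unless $\NP=\PSPACE$.
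We also give weakly reducible diagrams in which every weak reduction has doubly exponential complexity.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Heegaard splitting} $(\Sigma,H,H^*)$ of a closed, orientable $3$-manifold $M$ consists of two handlebodies that cover $M$ and meet exactly in their common boundary $\Sigma$.
A \emph{meridian} of a handlebody is an essential simple closed curve in its boundary that bounds a disk in it.
A \emph{Heegaard diagram} records the splitting by drawing on $\Sigma$ a cut system of meridians for each handlebody.
One would like to read properties of the splitting from its diagram.
We show that, for two basic properties, this is at least as hard as any computation in polynomial space.

We encode a diagram as a triangulated surface with the curves in its $1$-skeleton, so no compression of the input is involved.
Its \emph{size} is the number of triangles.
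The \emph{weight} of a curve transverse to a triangulation is the number of points in which it meets the $1$-skeleton.
Hardness refers to polynomial-time many-one reductions.

\subsection{Strong irreducibility}

A splitting is \emph{weakly reducible} if some meridian of $H$ is disjoint from some meridian of $H^*$, and \emph{strongly irreducible} otherwise \cite{CG}.
The \emph{Hempel distance} \cite{Hempel} is the distance between the two sets of meridians in the curve graph of $\Sigma$.
Strong irreducibility means that it is at least two.

The rectangle condition of Casson--Gordon is a sufficient criterion for strong irreducibility, and Koda--Takao \cite{KT} extended it to arbitrary disk systems.
Kwon--Kang--Lee \cite{KKL} showed that the Casson--Gordon condition is not necessary, and proposed looking for a weaker one that detects strong irreducibility.
On the algorithmic side, Masur--Schleimer \cite{MS} compute the distance up to an error depending on the genus, and Colding--Gabai--Ketover \cite{CGK} classify the irreducible splittings of non-Haken hyperbolic manifolds.
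Bachman--Derby-Talbot--Sedgwick \cite{BDS} proved that computing the Heegaard genus is $\NP$-hard.
We know of no earlier lower bound for the following problem.

\begin{theorem}\label{thm_si}
It is $\PSPACE$-hard to decide whether a Heegaard diagram represents a strongly irreducible splitting, even for diagrams of closed hyperbolic $3$-manifolds.
\end{theorem}
\noindent
The diagrams are constructed in Section~\ref{sec_examples}, and the proof is in Subsection~\ref{sub_si}.

Normal surface theory finds a single compressing disk of at most exponential complexity \cite{HLP}.
Disjoint pairs of disks behave differently.

\begin{theorem}\label{thm_size}
There are a constant $\varepsilon>0$ and weakly reducible Heegaard diagrams of closed hyperbolic $3$-manifolds, of arbitrarily large size $n$, in which every disjoint pair of a meridian of $H$ and a meridian of $H^*$ has total weight at least $2^{2^{n^\varepsilon}}$.
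\end{theorem}
\noindent
This statement assumes nothing from complexity theory.
We prove it in Subsection~\ref{sub_size}.

\subsection{Finiteness of Goeritz groups}

The \emph{Goeritz group} is the mapping class group of the oriented pair $(M,H)$.
It embeds in the mapping class group of $\Sigma$.
It is infinite when the distance is at most one, and Johnson \cite{Johnson10} proved that it is finite when the distance is at least four.
Zou \cite{Zou} announced finiteness at distance three.
At distance two it is finitely generated if $M$ is hyperbolic \cite{Iguchi}, and both finite and infinite groups occur \cite{IK,Johnson11}.
The double rectangle condition of Lustig--Moriah \cite{LM}, generalized in \cite{KT}, is a sufficient criterion for finiteness.
Koda--Takao point out that it is unknown what distinguishes the two cases at distance two.
We show that distinguishing them is as hard as predicting a polynomial-space computation.

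\begin{theorem}\label{thm_goeritz}
It is $\PSPACE$-hard to decide whether a Heegaard diagram represents a splitting with finite Goeritz group.
This holds even if the manifold is promised to be closed and hyperbolic, the distance to be exactly two, and the group to be finite or virtually infinite cyclic.
\end{theorem}
\noindent
The proof is in Subsection~\ref{sub_goeritz}.

An \emph{efficient criterion} for a property is a polynomial-time test, applied to a diagram and a certificate of polynomial length, that passes only if the splitting has the property.
The rectangle conditions are such tests with empty certificate.
A criterion is \emph{complete} if every diagram with the property passes with some certificate.

\begin{corollary}
Unless $\NP=\PSPACE$, there is no complete efficient criterion for strong irreducibility, for weak reducibility, for finiteness of the Goeritz group, or for its infiniteness.
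\end{corollary}
\begin{proof}
Such a criterion puts the property in $\NP$.
All four properties are $\PSPACE$-hard by Theorems~\ref{thm_si} and~\ref{thm_goeritz}, since $\PSPACE$ is closed under complement.
\end{proof}

These are lower bounds only: we do not prove that the problems lie in $\PSPACE$.
The genus of our examples grows with their size.

The idea is to build a Heegaard surface whose isotopies are confined to the orbit of a reversible circuit.
The surface runs along the orbit until it meets a weak reduction, reaches a dead end, or returns to itself by a homeomorphism of infinite order.
The use of waves goes back to Casson--Gordon, and our positions resemble the crudely normal surfaces of \cite{CGK}.
The hardness of iterating a reversible computation comes from Lange--McKenzie--Tapp \cite{LMT} and Eppstein \cite{Eppstein}.
Reversible circuits were used in a different way in $3$-manifold topology by Kuperberg--Samperton \cite{KS}.

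\section{Definitions}\label{sec_definitions}

In this section, we associate Heegaard splittings to a presentation, and define the moves used to study them.

A \emph{presentation} $K$ consists of finitely many \emph{letters} and finitely many \emph{relators}, which are cyclic words in the letters and their inverses.
A word may be listed more than once.
An \emph{incidence} is an occurrence of a letter in a relator.
The incidences are the edges of a bipartite graph $\Gamma_K$ whose vertices are the letters and the relators.
We assume that $\Gamma_K$ is connected and that all its vertices have degree at least three.

A \emph{subpresentation} $L$ is a set of letters and relators that contains the letters of its relators.
An \emph{expansion} adds to $L$ a relator $t$ and a letter $e\notin L$, where $e$ occurs exactly once in $t$ and the other letters of $t$ are in $L$.
The inverse move is a \emph{collapse}.
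A \emph{basis} is a set of letters that can be expanded to a subpresentation containing all letters.

\subsection{Heegaard splittings from presentations}

For each vertex $v$ of $\Gamma_K$, of degree $d$, take a prism $B_v$ over a $2d$-gon.
Call its vertical faces alternately \emph{squares} and \emph{strips}.
Assign the squares to the incidences at $v$, in the cyclic order of the word if $v$ is a relator, and in any order if $v$ is a letter.
Let $R$ consist of the end faces of the letter prisms and the strips of the relator prisms.
Let $R^*$ consist of the other end faces and strips.
Every square has two opposite sides in $R$ and two in $R^*$.

For each incidence, glue its two squares, respecting $R$, $R^*$ and the orientation.
There are two ways to do so.
Choose them so that the middle horizontal polygon of each relator prism, extended to the axes of the adjacent letter prisms, spells its relator in those axes.
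We obtain a handlebody $X$ with $\partial X=R\cup R^*$.
Let $s$ denote the multicurve $R\cap R^*$.
We assume that $R$ is connected.

The \emph{sides} of $R$ are the sides of squares that lie in $R$.
They are essential arcs that cut $R$ into disks, and $\chi(R)<0$.
The same holds for every component of $R^*$.

For a subpresentation $L$, let $|L|$ denote the union of $R$, the axes of the letters of $L$, and the extended polygons of the relators of $L$.
Expansions and collapses do not change the isotopy class of a regular neighborhood of $|L|$.
Fix a basis $E$.
Let $C$ be a regular neighborhood of $|E|$, let $C^*$ be the closure of its complement in $X$, and let $F=C\cap C^*$, with $\partial F=s$.
Then $C$ is a collar of $R$ with a $1$-handle for each letter of $E$.
Dually, $C^*$ is a collar of $R^*$ with a $1$-handle for each relator not used in expanding $E$.

Attach a copy $Y$ of $R$ along $s$.
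Its \emph{sides} are the copies of those of $R$.
Let $U$ and $U^*$ be handlebodies bounded by $R\cup Y$ and $R^*\cup Y$.
Then
\[
\Sigma=F\cup Y,\qquad H=C\cup U,\qquad H^*=C^*\cup U^*
\]
is a Heegaard splitting of the closed, orientable manifold $M=X\cup U\cup U^*$.

\begin{definition}
We say that $U$ is \emph{$k$-twisted} if every meridian of $U$, in minimal position with $s$, contains at least $k$ arcs isotopic to each side of $R$ and of $Y$.
We define this for $U^*$ using $R^*$ and $Y$.
\end{definition}

\subsection{Positions and flips}

A \emph{state} is a set $\sigma$ of squares.
In each square draw two disjoint arcs joining its corners, parallel to the sides in $R^*$ if the square is in $\sigma$, and to the sides in $R$ otherwise.
These arcs and $s$ form disjoint circles on the boundary of each prism.
Span them by disjoint disks, called \emph{polygons}, to obtain a surface $F_\sigma$.
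Let $L(\sigma)$ consist of the letters with at least one square in $\sigma$ and the relators with all squares in $\sigma$.
Then $F_\sigma$ cuts off a regular neighborhood of $|L(\sigma)|$.
The polygons are arranged as follows.
\begin{itemize}
\item A letter prism with $j\geq1$ squares in $\sigma$ contains $j$ polygons. They are cyclically ordered, and each of these squares has its arcs on consecutive polygons.
\item The prism of a relator in $L(\sigma)$ contains two polygons, and each square has one arc on each.
\item In the prism of any other relator, the two arcs of a square in $\sigma$ lie on one polygon.
\end{itemize}
The construction has a \emph{duality}, which exchanges letters with relators, $\sigma$ with its complement, and starred objects with unstarred ones.

A \emph{position} is a pair $\xi=(\sigma,h)$, where $h$ is a homeomorphism of $X$ that is the identity on $\partial X$ and takes $F$ to $F_\sigma$.
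We identify positions with the same state whose restrictions to $F$ are isotopic relative to $s$.
The arcs in the squares pull back to a system $A_\xi$ of arcs that cuts $F$ into polygons.

A \emph{wave} of a curve or arc in $F$ is a subarc in a polygon that joins the two arcs of one square $Q$.
It is a \emph{down-wave} if $Q\in\sigma$, and an \emph{up-wave} otherwise.
Suppose that, in the other prism containing $Q$, these two arcs lie on different polygons.
Then a boundary compression along the wave is an isotopy from $F_\sigma$ to $F_{\sigma'}$, where $\sigma'$ differs from $\sigma$ only in $Q$.
It splits one polygon and joins two others.
We call the resulting change of position a \emph{flip}.
It changes $A_\xi$ by surgery along the wave.
In particular, it removes two intersections from an embedded $1$-manifold containing the wave, and adds none to a $1$-manifold disjoint from the wave.

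The \emph{valence} of a letter in $L$ is the number of its occurrences in relators of $L$.
The \emph{covalence} of a relator outside $L$ is the number of occurrences in it of letters outside $L$.

\begin{definition}
A subpresentation $L$ is \emph{stable} if it satisfies the following conditions and their duals.
\begin{itemize}
\item[(1)] Every letter of $L$ has positive valence.
\item[(2)] In the subgraph of $\Gamma_K$ spanned by the relators of $L$ and the letters of $L$ of valence at most two, no non-backtracking path of positive length begins and ends at letters of valence one.
\item[(3)] Some relator of $L$ contains only letters of valence at least four.
\end{itemize}
In the duals, the letters of $L$, the relators of $L$, and valence are replaced by the relators outside $L$, the letters outside $L$, and covalence.
\end{definition}

Suppose that $L(\sigma)$ is stable.
A down-wave lies either in the prism of a relator outside $L(\sigma)$, or in a letter prism with only one square in $\sigma$.
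By (1), the two prisms at a square of $\sigma$ are not both of these kinds.
So every down-wave gives a flip, which leaves $L(\sigma)$ unchanged in the first case and collapses it in the second.
Dually, every up-wave gives a flip, which leaves $L(\sigma)$ unchanged or expands it.

\section{Examples}\label{sec_examples}

In this section, we turn a reversible circuit into two Heegaard diagrams of polynomial size.

A \emph{circuit} of width $r$ and depth $T$ is a permutation $\Phi$ of $\{0,1\}^r$ given as a composition of $T$ layers.
Each layer consists of invertible gates on disjoint sets of at most three consecutive bits.
We assume $r\geq10$ and $T\geq100$, by padding.
We use the following fact, due to Jacopini--Mentrasti--Sontacchi; see \cite[Section~2]{Eppstein}.
If a permutation of bit strings and its inverse are computable in polynomial time, then one can construct in polynomial time a reversible circuit that computes it, using additional bits that start and end at zero.
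Adding swaps makes the gates act on consecutive bits.

\begin{lemma}[\cite{LMT,Eppstein}]\label{lem_orbit}
Given a circuit $\Phi$ and a string $y$ with first bit $0$, it is $\PSPACE$-hard to decide whether some $\Phi^i(y)$ has first bit $1$.
\end{lemma}
\begin{proof}
Consider the undirected configuration graph of a deterministic polynomial-space machine that halts on its input.
The component of the initial configuration is a tree with exactly one halting configuration.
Order the directed edges leaving each vertex cyclically.
The permutation ``reverse the edge and pass to the next one'' and its inverse are computable in polynomial time, and its orbit contains all directed edges of the tree.
Encode a directed edge by a string whose first bit says whether it starts at an accepting configuration, and fix all other strings.
Now apply the fact above.
\end{proof}

Fix such $\Phi$ and $y$, and let $N=Tr$.
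For $i\in\Z$ and $0\leq j<r$, let $x_{ir+j}$ be bit number $j$ after applying $i$ layers to $y$, where the layers are repeated cyclically in both directions.
This sequence is periodic.
Our letters are the elements of $\Z/N\times\{0,1\}$, and we call the first coordinate of a letter its \emph{address}.
Set
\[
e_p=(p,x_p),\qquad z=(0,1),\qquad u=e_{10r},\qquad v=e_{30r}.
\]
Some $e_p$ equals $z$ exactly when the answer in Lemma~\ref{lem_orbit} is yes.

Given $p\in\Z/N$, any seven letters $f_{p-3},\dots,f_{p+3}$ with the indicated addresses determine letters $f_{p-r},f_{p-r+1},f_{p+r-1},f_{p+r}$, by applying the adjacent layers backward and forward.
They define the \emph{rule relator}
\[
f_{p-r}\,f_{p-r+1}\,f_{p-3}^3f_{p-2}^3\cdots f_{p+3}^3\,f_{p+r-1}\,f_{p+r}^{-1},
\]
of length $25$.
For $p\in\Z$, let $t_p$ denote the rule relator with $f_q=e_q$.
For each letter $e\neq u,v$, take also three copies of the \emph{auxiliary relator} $eu^3v^3$.
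We define two presentations.
\begin{itemize}
\item $K_1$ has all rule relators, the auxiliary relators, and $z^4$.
\item $K_2$ has the rule relators not containing $z$, and the auxiliary relators.
\end{itemize}
The auxiliary relators ensure our standing assumptions, including the connectedness of $R$.

Let $E_p=\{e_{p-r},\dots,e_{p+r-1}\}$.
The set $E=E_{r+1}$ is a basis for both presentations: expand by $t_{r+1},\dots,t_{29r}$ to reach $u$ and $v$, and then use auxiliary relators.
Moreover, $E_p$ and $E_{p+1}$ differ by an expansion and a collapse whenever $t_p$ is a relator.

Let $J$ be the maximal interval of integers containing $r+1$ on which $t_p$ does not contain $z$.
By periodicity, $J$ is finite if the answer is yes, and $J=\Z$ otherwise.
Let $\ell=4r$.
For an interval $[i,j]\subset J$ with $\ell-1$, $\ell$ or $\ell+1$ elements, the \emph{window} $L[i,j]$ consists of the relators $t_i,\dots,t_j$ and the letters $e_{i-r},\dots,e_{j+r}$.
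It collapses to $E_i$.
A position $(\sigma,h)$ is \emph{admissible} if $L(\sigma)$ is a window.

\begin{lemma}\label{lem_windows}
In both presentations, every window $L[i,j]$ is stable.
Its only collapses remove $t_i$ or $t_j$.
Its only expansions add $t_{i-1}$ or $t_{j+1}$, when these are relators.
\end{lemma}
\begin{proof}
The letters $e_{i-r}$ and $e_{j+r}$ have valence one.
The letter $e_q$ has valence at least three for $i-3\leq q\leq j+3$, and all other letters have valence two.
So the non-trivial components of the graph in (2) are the path
\[
e_{i-r},\ t_i,\ e_{i-r+1},\ t_{i+1},\ \dots,\ e_{i-4},\ t_{i+r-4}
\]
and a similar, disjoint path beginning with $e_{j+r}$.
This gives (1), (2) and the assertion on collapses.
Any $t_p$ with $i+r\leq p\leq j-r$ gives (3).

A window contains at most one of $u$ and $v$, and does not contain $z$.
Hence a relator outside it of covalence at most two is a rule relator whose seven cubed letters are in the window.
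It is therefore some $t_p$ with $j<p\leq j+r-3$ or $i-r+3\leq p<i$.
In the first range, $t_{j+1}$ misses only $e_{j+r+1}$, and every other $t_p$ misses exactly $e_{p+r-1}$ and $e_{p+r}$.
The second range is symmetric, and involves different addresses since $N\geq100r$.
So the graph in the dual of (2) consists of isolated vertices and parts of two disjoint paths, each with at most one relator of covalence one.
This gives the duals of (1) and (2), and the assertion on expansions.
For the dual of (3), take a letter other than $u$ and $v$ whose address is at distance more than $2r$ from all addresses of the window.
\end{proof}

Call the example \emph{closed} if $K=K_2$, or if $K=K_1$ and $J=\Z$.
In a closed example, Lemma~\ref{lem_windows} gives the following.
\begin{itemize}
\item[($\ast$)] If $\xi$ is admissible and its window has at most $\ell$ relators, then the flip along any up-wave is admissible. If it has at least $\ell$ relators, then the flip along any down-wave is admissible.
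\end{itemize}

We next construct the handlebodies $U$ and $U^*$.

\begin{lemma}\label{lem_twisted}
Cut systems for $k$-twisted handlebodies $U$ and $U^*$ can be drawn in time polynomial in $k$ and the size of $K$.
\end{lemma}
\begin{proof}
Let $S$ be $R\cup Y$ or $R^*\cup Y$.
For a curve $\alpha$, let $d_\alpha$ be the distance between projections to the annulus around $\alpha$ \cite[Section~2.4]{MM}.
We use its standard properties, which hold up to a universal additive error.
It satisfies the triangle inequality.
The $m$th power of a multitwist containing the Dehn twist $\tau_\alpha$ moves projections by $|m|$.
Two multicurves at distance $d$ have a minimal position in which one crosses a neighborhood of $\alpha$ radially and the other spirals $d$ times in it.
In particular, $d$ is at most their intersection number.

The sides in $S$ unite to a multicurve in minimal position with $s$.
Discard parallel components, and call the result $\gamma=\bigcup\gamma_i$.
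Extend $\gamma$ to a pants decomposition $P_0$ of polynomial weight, for instance by level curves of a Morse function.
Call a curve \emph{seamed} for a pants decomposition if, in minimal position, it joins every two boundary circles of every pair of pants by an arc.

There is a connected curve $\delta$ seamed for $P_0$, of polynomial weight.
Indeed, take three such arcs in each pair of pants and match their ends.
Whenever two components cross the same curve of $P_0$, switch the matching there, which merges them.
For a universal constant $m$, each $\tau_\delta^{-m}(\gamma_i)$ spirals around $\delta$, and so is seamed for $P_0$.
Thus each $\gamma_i$ is seamed for $P_1=\tau_\delta^m(P_0)$.

Let $U_1$ be the handlebody in which $P_1$ bounds disks.
A meridian $\mu$ of $U_1$ is either in $P_1$, or contains an essential arc in a pair of pants with both ends on one boundary circle.
Such an arc crosses the arc of $\gamma_i$ joining the other two circles.
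Hence, in the universal cover of $S$, some lift of $\gamma_i$ is crossed by a lift of $\mu$ and by a disjoint lift of a curve of $P_1$.
So $d_{\gamma_i}(\mu,P_1)$ is universally bounded.

Now apply to $U_1$ the $m'$th power of the multitwist along $\gamma$, where $m'$ exceeds $k+|P_1\cap s|$ by a large universal constant.
Every meridian of the new handlebody spirals more than $k$ times around each $\gamma_i$, relative to $s$.
This handlebody is $k$-twisted.
All curves used have polynomial weight.
\end{proof}

It remains to draw the diagram.
Attach to $U$ a $1$-handle for every letter.
Then $M$ is obtained by adding $2$-handles along the relators and along a cut system of $U^*$, and a $3$-handle.
These curves have polynomial weight in a fixed triangulation of polynomial size.
Cancel the letters outside $E$ in the order in which we expanded $E$.
Cancelling $e_{p+r}$ replaces each passage over its handle by a copy of the rest of $t_p$.
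So the weight $w_q$ of the path that finally replaces a passage over $e_q$ satisfies
\[
w_{p+r}\leq w_{p+r-1}+23\max_{q\leq p+3}w_q+w,
\]
where $w$ is polynomial.
The maximum of $w$ and the $w_q$ thus grows by a factor $O(r)$ in $r-3$ steps, and there are only $28r$ steps.
Each remaining letter is replaced by the inverse of $u^3v^3$.
We obtain, in polynomial time, a Heegaard diagram of $(\Sigma,H,H^*)$ of polynomial size.

Let $a_i$ denote the meridians of the $1$-handles of $C$, and $b_j$ those of $C^*$.
The same estimate gives a polynomial bound $\kappa$ for all $|a_i\cap b_j|$, independent of $U$ and $U^*$.
We take $k=\kappa+5$.
The first $\ell$ cancellations give an admissible position $\xi_0=(\sigma_0,h_0)$ with $L(\sigma_0)=L[r+1,5r]$, and $s\cup A_{\xi_0}$ also has polynomial weight.

\section{Proofs}

In this section, we prove the three theorems using the splittings of Section~\ref{sec_examples}.
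We begin with two facts about the pieces of $M$.

\begin{lemma}\label{lem_lifts}
The components of $R$ and $R^*$ are $\pi_1$-injective in $X$.
In the universal cover of $X$, a lift of $R$ and a lift of a component of $R^*$ meet in at most one line.
\end{lemma}
\begin{proof}
The lifted prisms form a tree.
A face in $R$ or $R^*$ contains at most one side of each square.
So a lift of either surface meets each prism in at most one face, and is simply connected.
The prisms meeting two given lifts form a subtree.
In each of them, the two faces share exactly one segment of $s$.
In each square between two of them, the two sides share exactly one corner.
Hence the segments form a single line.
\end{proof}

Since $U$ is $k$-twisted, each of its meridians meets $s$ at least ten times, and meets every essential curve disjoint from $s$.
So $R$ and $Y$ are incompressible in $U$.
Also, every incompressible annulus in $U$ with boundary disjoint from $s$ is boundary parallel, since otherwise a boundary compression gives a meridian disjoint from it.
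By Thurston's theorem \cite{Morgan} and doubling, $U\setminus s$ has a hyperbolic metric of finite volume with totally geodesic boundary.
By Mostow--Prasad rigidity, the mapping class group of $(U,s)$ is finite.
The same holds for $U^*$.

\subsection{Hyperbolicity}

\begin{lemma}\label{lem_hyperbolic}
The manifold $M$ is hyperbolic.
\end{lemma}
\begin{proof}
The decomposition of $M$ defines a complex of groups with fundamental group $\pi_1(M)$.
It has vertices $X$, $U$, $U^*$, an edge for each component of $R$, $R^*$, $Y$, and a triangle for each component of $s$.
The local link at a vertex is the bipartite graph dual to the lifts of $s$ in the boundary of the universal cover of that piece.
At $X$ it has girth at least four, by Lemma~\ref{lem_lifts}.
At $U$ and $U^*$ it has girth at least ten.
Indeed, a shorter cycle gives a singular compressing disk meeting $s$ fewer than ten times, and the cut-and-paste in the loop theorem does not increase this number.

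Make the triangles hyperbolic, with angles $\pi/2$, $\pi/5$, $\pi/5$.
A complex of groups of curvature at most $-1$ is developable, with $\mathrm{CAT}(-1)$ universal development $Z$ \cite[Theorem~III.$\mathcal C$.4.17]{BH}.
The universal cover of $M$ is a complex of contractible spaces over $Z$, so $M$ is aspherical.

Let $g\neq1$ in $\pi_1(M)$ fix a point of $Z$.
A non-trivial element of $\pi_1(U)$ stabilizes at most two boundary planes of the hyperbolic structure above, and if two, then they are adjacent along a lift of $s$.
So a vertex of type $U$ or $U^*$ lies in at most one maximal simplex of the fixed set of $g$.
This set is connected, and each simplex has at most one vertex of type $X$.
Hence the fixed set lies in the star of a vertex.

Suppose that $\pi_1(M)$ contains $\Z^2$.
Then some non-trivial $g\in\Z^2$ fixes a point, for otherwise $\Z^2$ would act freely and discretely on an axis.
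The group $\Z^2$ preserves the bounded fixed set of $g$, and hence fixes a point.
This is impossible, since all stabilizers are free.
By geometrization, $M$ is hyperbolic.
\end{proof}

\subsection{Strong irreducibility}\label{sub_si}

Homotopies of arcs below fix the endpoints.
A \emph{lasso} for $C$ is an essential arc in $F$ that is homotopic in $C$ into $s$, or an essential closed curve in $F$ that is null-homotopic in $C$.
For a side $c$ of $R$, a \emph{$c$-arc} is an arc in $F$ that is homotopic in $C$ to a path obtained by extending $c$ along $s$.
For a properly embedded $1$-manifold $a\subset F$, let
\[
m(a)=\min_c\ \#\{\text{components of $a$ that are lassos for $C$ or $c$-arcs}\}.
\]
Define $m^*(a)$ dually.
These notions do not depend on a position.

\begin{lemma}\label{lem_meridian}
Let $a$ be a meridian of $H$ in minimal position with $s$.
Then $m(a\cap F)\geq1$.
If $a$ is not null-homotopic in $C\cup Y$, then $m(a\cap F)\geq k$.
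\end{lemma}
\begin{proof}
The handlebody $H$ is the union of $C$ and $U$ along the incompressible surface $R$.
If $a$ misses $s$, then it lies in $F$ and bounds a disk in $C$, and we are done.
Otherwise let $\Delta$ be a disk in $H$ bounded by $a$ and meeting $R$ only in arcs.
These cut $\Delta$ into regions lying alternately in $C$ and $U$.
Fix a side $c$, and call an arc of $\Delta\cap R$ \emph{marked} if it is inessential in $R$ or isotopic to $c$.

Let $\mu\subset\partial U$ be the boundary of a region in $U$.
Its arcs in $Y$ are essential.
Regard $\mu$ as a cyclic path in the graph of groups of $\partial U$ split along $s$.
It backtracks exactly at its inessential arcs in $R$, of which there are, say, $q$.
If $\mu$ is trivial in $\partial U$, then $q\geq2$.
Otherwise $\mu$ is a meridian of $U$, and its reduced form has $k$ arcs isotopic to $c$.
The reduced form is made of subpaths of the reduced pieces between the backtracks, so all but at most $q$ of its arcs are arcs of $\mu$.
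Hence $\mu$ has at least $k$ marked arcs.

In either case, every region in $U$ has at least two marked arcs.
So beyond each marked arc of such a region we can continue outward through marked arcs until we reach an outermost region, which lies in $C$.
Its arc in $a$ is a lasso or a $c$-arc.
This gives one such arc in all cases, and $k$ of them if some $\mu$ is non-trivial in $\partial U$.
If every $\mu$ is trivial, then $a$ is null-homotopic in $C\cup Y$.
\end{proof}

A path in $F$ is \emph{tight} for $\xi$ if no subpath in a polygon has both ends on the same arc of $A_\xi$.

\begin{lemma}\label{lem_wave}
Let $\xi$ be admissible.
There is a side $c$ of $R$ such that every tight $c$-arc and every tight lasso for $C$ contains a down-wave.
\end{lemma}
\begin{proof}
Identify $F$ with $F_\sigma$.
Let $t$ be a relator as in condition (3).
Let $c$ be a side in $R$ of one of its squares, pushed slightly into $B_t$.

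Let $\alpha$ be a tight lasso or $c$-arc.
Extend it along $s$ and tighten it, to obtain a path $\widehat\alpha$ such that either $\widehat\alpha$ or $\widehat\alpha\cup c$ is a null-homotopic loop in $C$.
In the first case we tighten cyclically.
A tight path along $s$ has no waves, and cancellation occurs only at the two junctions.
So all but at most two waves of $\widehat\alpha$ are waves of $\alpha$.
It suffices to find three down-waves in $\widehat\alpha$.

Take a null-homotopy in $C$ transverse to the squares, and remove circles from their preimage.
The remaining arcs cut the disk into a tree of regions.
Call an arc \emph{crossing} if its ends lie on different arcs of $A_\xi$.
Such an arc lies in a square of $\sigma$.
By tightness, a leaf not containing $c$ is cut off by a crossing arc and gives a down-wave.

\begin{claim}
If a region in a letter prism with $j$ squares in $\sigma$ has a crossing arc, then it has at least $\min(j,4)$ arcs.
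\end{claim}
\begin{proof}
Along the boundary of the region, each crossing arc steps to an adjacent polygon in the cyclic order.
If all steps have the same direction, there are at least $j$.
Otherwise the direction reverses at least twice.
At each reversal, tightness forces a non-crossing arc between the two crossing arcs.
\end{proof}

Suppose that $\alpha$ is a $c$-arc.
The ends of $c$ lie on different polygons of $B_t$, so the region containing $c$ has a crossing arc.
By (3) and the claim, the adjacent region has at least four arcs.
Thus there are three leaves not containing $c$.

Suppose that $\alpha$ is a lasso and that there are only two leaves, so the tree is a path.
Call a prism \emph{terminal} if it belongs to a relator outside $L(\sigma)$, or to a letter with only one square in $\sigma$.
Both leaves lie in terminal prisms.
Follow the path from one leaf to the next region in a terminal prism.
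Each intermediate region is entered through a crossing arc whose ends lie on different polygons.
Hence it is left through a crossing arc, and by tightness this lies in a different square.
By the claim, each intermediate letter has exactly two squares in $\sigma$.
We obtain a non-backtracking path in $\Gamma_K$.
Delete its ends if they are relators.
By (1), what remains has positive length and begins and ends at letters of valence one.
This contradicts (2).
\end{proof}

Lemmas~\ref{lem_meridian} and~\ref{lem_wave} also hold in dual form.
The next lemma plays the part of the rectangle condition.

\begin{lemma}\label{lem_intersect}
Suppose that the example is closed.
Let $a$ and $b$ be transverse, properly embedded $1$-manifolds in $F$, without trivial circles and with no bigons between them.
If $m(a)\geq1$ and $m^*(b)\geq1$, then
\[
|a\cap b|\geq\max\{m(a),m^*(b)\}.
\]
\end{lemma}
\begin{proof}
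By duality, it suffices to derive a contradiction from $|a\cap b|<m(a)$.
Choose an admissible position $\xi$, and a representative of $A_\xi$, minimizing $(|b\cap A_\xi|,|a\cap A_\xi|)$ lexicographically.
Then $a$ and $b$ are tight, since pushing $A_\xi$ across an innermost bigon lowers one entry and does not raise the other.

If the window has at most $\ell$ relators, flip along an up-wave of $b$, which exists by the dual of Lemma~\ref{lem_wave}.
This lowers the first entry.
Otherwise, note that $m(a)$ components of $a$ contain down-waves, and one of these waves misses $b$.
Flipping along it lowers the second entry and preserves the first.
In both cases the new position is admissible by ($\ast$), a contradiction.
\end{proof}

\begin{lemma}\label{lem_distance}
A closed example has Hempel distance exactly two.
An example that is not closed is weakly reducible.
\end{lemma}
\begin{proof}
Disjoint meridians of $H$ and $H^*$ can be put in minimal position with $s$ while staying disjoint.
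In a closed example this contradicts Lemmas~\ref{lem_meridian} and~\ref{lem_intersect}.
An essential curve in $Y$ misses $a_1$ and $b_1$, so the distance is two.

If the example is not closed, then $K=K_1$ and some $E_p$ contains $z$.
All $t_q$ are relators, so $C$ is isotopic to a regular neighborhood of $|E_p|$.
The relator $z^4$ gives a disk in $C^*$ whose boundary runs four times over the handle $z$ and over no other.
This boundary is homologically non-trivial, and misses the meridian of any other handle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_si}]
By Lemma~\ref{lem_distance}, the splitting built from $K_1$ is strongly irreducible exactly when the answer in Lemma~\ref{lem_orbit} is no.
Its diagram is constructed in polynomial time, and the manifold is hyperbolic by Lemma~\ref{lem_hyperbolic}.
\end{proof}

\subsection{Size of weak reductions}\label{sub_size}

We use the following notation here and in the next subsection.
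Let $\Lambda\subset R$ be the graph dual to the sides, with a vertex at the center of each end face in $R$ and an edge through each strip in $R$.
Each relator gives a loop made of axes and edges of $\Lambda$.
Suppose that all $t_p$ are relators.
Starting from the axes of $E$, and requiring the loops $t_p$ to be trivial, we obtain a homotopy class of paths in $C$ for every $q\in\Z$.
We denote it by $\mathbf e_q$.

Along a sequence of admissible flips from $\xi_0$, the interval $[i,j]$ of the window changes one end at a time.
In each of these positions, the axis of the letter $e_q$ of the window represents $\mathbf e_q$.
Indeed, the axis is homotopic in $C$, up to paths in $R$, to an arc of any of its squares in $\sigma$, and a flip changes the arcs of only one square.

\begin{proof}[Proof of Theorem~\ref{thm_size}]
Let $\Phi$ add one modulo $2^\lambda$, with the most significant bit first, and let $y=2^{\lambda-2}$.
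Use $K_1$.
The diagram is weakly reducible, has size polynomial in $\lambda$, and $J$ extends more than $2^{\lambda-2}$ beyond the initial window in both directions.

Let $a$ and $b$ be disjoint meridians of $H$ and $H^*$ of total weight $w$.
After removing their bigons with $s$, they meet $A_{\xi_0}$ in at most $w'$ points, where $w'/w$ is polynomial in $\lambda$.
Repeatedly tighten and flip, along an up-wave of $b$ if the window has at most $\ell$ relators, and along a down-wave of $a$ otherwise.
Every step lowers the number of intersections, so we eventually leave the admissible positions, at an end of $J$.
Hence there is an interval $J'$ of $2^{\lambda-2}$ integers such that each $e_q$ with $q\in J'$ appears in a position with $|a\cap A_\xi|\leq w'$.

Let $p$ be the middle of $J'$, and let $c$ be a side in $R$ of a square of $t_p$.
The proof of Lemma~\ref{lem_meridian} gives an embedded disk $\Delta\subset C$ bounded by a lasso or $c$-arc $\alpha\subset a$ and a possibly empty arc $\rho\subset R$.
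We may take $\rho$ to cross the sides minimally, to miss $\Lambda$ if $\alpha$ is a lasso, and to meet $\Lambda$ once, in the edge dual to $c$, otherwise.
Fix a lift $\widetilde\Delta$ in the universal cover of $C$.
Call a lifted path \emph{cut} if $\widetilde\Delta$ separates its ends.
For an interval $I$, let $\nu(I)$ be the number of cut lifts of the paths $\mathbf e_q$ with $q\in I$.

In each position above, $\rho$ crosses the sides at most $w'$ times, because it is homotopic in $X$ to $\alpha$.
So $\Delta$ meets the squares in at most $w'$ arcs.
The class $\mathbf e_q$ is represented by an arc across a square together with two half-edges of $\Lambda$, and so can be made to meet $\Delta$ at most $w'+1$ times.
Therefore
\[
\nu(J')\leq(w'+1)\,|J'|.
\]

On the other hand, $\nu([p-r,p+r])\geq1$.
If $\alpha$ is a lasso, this holds because $\Delta$ is essential and $\Lambda$ with the axes of $E_p$ carries $\pi_1(C)$.
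If $\alpha$ is a $c$-arc, then one lift of $t_p$ passes exactly once through the only cut edge over $\Lambda$, and so contains a cut lift of some $\mathbf e_q$.

\begin{claim}
If $I^+$ is the $2r$-neighborhood of an interval $I$, then $\nu(I^+)\geq12\,\nu(I)$.
\end{claim}
\begin{proof}
Consider the incidence graph of the lifts of all $\mathbf e_q$ and all loops $t_{q'}$.
It immerses in the tree of prisms in the universal cover of $X$, so it is a forest.
Each lift of $\mathbf e_q$ lies in $25$ lifted loops.
The loops through the cut edge over $\Lambda$ all map to one prism, so at most one of the $25$ is among them.
Every other lifted loop contains an even number $d$ of cut paths.
Sum over those of these loops that contain a path counted by $\nu(I)$.
Then $\sum d\geq24\,\nu(I)$ and each $d\geq2$.
Since the graph is a forest, $\nu(I^+)\geq\sum(d-1)\geq12\,\nu(I)$.
\end{proof}

It follows that $(w'+1)|J'|\geq12^{\lfloor|J'|/4r\rfloor-1}$.
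Since $r$ is polynomial in $\lambda$, we have $w\geq2^{2^{\lambda/2}}$ for large $\lambda$.
This proves the theorem.
\end{proof}

\subsection{Finiteness of Goeritz groups}\label{sub_goeritz}

In this subsection the example is closed.
Let $G$ be its Goeritz group.
Let $G_0$ be the subgroup represented by homeomorphisms that are the identity on $U\cup U^*$.

\begin{lemma}\label{lem_index}
The subgroup $G_0$ has finite index in $G$.
\end{lemma}
\begin{proof}
Let $\varphi\in G$.
The meridians $\varphi(a_i)$ and $\varphi(b_j)$ intersect at most $\kappa<k$ times.
By Lemmas~\ref{lem_meridian} and~\ref{lem_intersect}, they are null-homotopic in $C\cup Y$ and $C^*\cup Y$, respectively.
The $a_i$ normally generate the kernel of $\pi_1(\Sigma)\to\pi_1(C\cup Y)$.
Hence $G$ preserves this kernel, and acts by outer automorphisms on $\pi_1(C\cup Y)$.
This group is the free product of the closed surface group $\pi_1(R\cup Y)$ and a free group, so $G$ preserves the conjugacy class of the surface group.
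Thus each component $\beta$ of $\varphi(s)$ is freely homotopic in $C\cup Y$ into $R\cup Y$.
Dually, it is freely homotopic in $C^*\cup Y$ into $R^*\cup Y$.

\begin{claim}
The curve $\beta$ can be isotoped off $s$.
\end{claim}
\begin{proof}
Suppose that $\beta$ meets $s$ in minimal position.
If no arc of $\beta\cap F$ is a lasso for $C$, then $\beta$ is cyclically reduced in the graph of groups of $C\cup Y$ split along $s$.
Compare it with a cyclically reduced representative in $R\cup Y$.
We see that every arc of $\beta\cap F$ is then homotopic in $C$ to an essential path in $R$.
The dual statement also holds.

By Lemma~\ref{lem_intersect}, applied to disjoint copies, $\beta$ does not contain lassos for both $C$ and $C^*$.
Say it has none for $C$; the other case is dual.
Whether or not it has one for $C^*$, some arc of $\beta\cap F$ is homotopic in $C^*$ into $R^*$.
This arc is also homotopic in $C$ to an essential path in $R$.
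By Lemma~\ref{lem_lifts}, the ends of its lift lie on one lift of $s$.
So the path in $R$ is inessential, a contradiction.
\end{proof}

By the claim, the $G$-orbit of $s$ is a finite multicurve.
A subgroup of finite index therefore preserves each component of $s$ and its two sides, and hence $F$ and $Y$.
Since $R$ is incompressible in $H$, the compression body $C$ is the characteristic compression body of $F$ in $H$, which is unique up to isotopy \cite{Bonahon}.
The same holds for $C^*$.
So this subgroup preserves $U$ and $U^*$.
A further subgroup of finite index acts trivially up to isotopy on $(U,s)$ and $(U^*,s)$.
The two isotopies can be matched along $Y$, since $\chi(Y)<0$.
\end{proof}

The group $G_0$ acts freely on positions by $\varphi(\sigma,h)=(\sigma,h\varphi^{-1})$, and the action commutes with flips.

\begin{lemma}\label{lem_reach}
For every $\varphi\in G_0$, the position $\varphi\xi_0$ is obtained from $\xi_0$ by flips through admissible positions.
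\end{lemma}
\begin{proof}
Let $a$ consist of two parallel copies of each arc of $A_{\varphi\xi_0}$, one on each side.
Among the positions obtained from $\xi_0$ by admissible flips, choose $\xi=(\sigma,h)$ minimizing $|a\cap A_\xi|$.
Then $a$ is tight.

Let $\alpha$ be an arc of $a$ coming from a square $Q\notin\sigma_0$.
It is homotopic in $C$ to a side of $Q$ in $R$, pushed off the squares.
If $\alpha$ meets $A_\xi$, then a leaf of the homotopy gives a down-wave in $\alpha$, as in the proof of Lemma~\ref{lem_wave}.
Moreover, if $Q\in\sigma$, then the ends of that side lie on different polygons in one of the two prisms at $Q$.
So some arc of $a$ coming from $Q$ does meet $A_\xi$.
Dual statements hold for $Q\in\sigma_0$.

If $L(\sigma)$ has $\ell+1$ relators, then $\sigma\not\subset\sigma_0$, so $a$ has a down-wave.
If it has $\ell-1$, then $a$ has an up-wave.
By ($\ast$), both contradict minimality.
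So $L(\sigma)$ has $\ell$ relators, and any wave of $a$ would contradict minimality.
Hence $a$ misses $A_\xi$, and $\sigma=\sigma_0$.
Each arc of $A_\xi$ now lies between the two copies of the corresponding arc of $A_{\varphi\xi_0}$.
Since these arcs cut $F$ into disks, $\xi=\varphi\xi_0$.
\end{proof}

\begin{lemma}\label{lem_group}
The group $G_0$ is trivial if $J$ is finite, and infinite cyclic if $J=\Z$.
\end{lemma}
\begin{proof}
Consider the graph whose vertices are the pairs $(\sigma,[i,j])$ such that $L(\sigma)$ is the window $L[i,j]$, and whose edges are the flips.
Flips that remove different squares from one state are made along disjoint arcs, so they commute.
Fill in the cubes spanned by such flips.
Forgetting $\sigma$ maps the resulting complex onto the complex of intervals.
The latter is a chain of $2$-cubes, one for each interval with $\ell+1$ elements, with possibly an extra edge at each end.
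The preimage of a point in a given cell is a cube.
Its coordinates are the squares that join a letter of the smallest window of the cell to a relator outside the largest.
So our complex is contractible.
Therefore the result of admissible flips from $\xi_0$ depends only on the final vertex.

Let $\varphi\in G_0$.
By Lemma~\ref{lem_reach}, $\varphi\xi_0$ is reached at a vertex $(\sigma_0,[r+1+d,5r+d])$ for some $d\in\Z$.
The two windows have the same letters, so $N$ divides $d$.
They contain all $r$ bits at some stage of the circuit, so by reversibility $e_{q+d}=e_q$ for all $q$.
If $J$ is finite, this forces $d=0$, and $\varphi$ is trivial.

Suppose that $J=\Z$, and let $D$ be the least period of $(e_q)$.
Flipping to the vertex $(\sigma_0,[r+1+D,5r+D])$ gives a position $(\sigma_0,h_1)$.
Then $\psi=h_1^{-1}h_0$ defines an element of $G_0$, and the above shows that $\psi$ generates $G_0$.
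It takes $\mathbf e_q$ to $\mathbf e_{q+D}$.
The group $H_1(C,R)$ is free abelian on $E$, and in it
\[
[\mathbf e_{p+r}]=[\mathbf e_{p-r}]+[\mathbf e_{p-r+1}]+3\sum_{|i|\leq3}[\mathbf e_{p+i}]+[\mathbf e_{p+r-1}].
\]
The sum of the coordinates of $[\mathbf e_q]$ thus tends to infinity with $q$.
Since $H_1(C,R)$ is a quotient of $H_1(H)$, the element $\psi$ has infinite order.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_goeritz}]
The example built from $K_2$ is always closed.
By Lemmas~\ref{lem_hyperbolic} and~\ref{lem_distance}, it is a splitting of distance two of a hyperbolic manifold.
By Lemmas~\ref{lem_index} and~\ref{lem_group}, its Goeritz group is finite if the answer in Lemma~\ref{lem_orbit} is yes, and virtually infinite cyclic otherwise.
\end{proof}

\end{document}
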